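\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cq}{\C_{++}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\BigO}{\mathcal O}
\newcommand{\ls}{\lesssim}
\newcommand{\cf}{\emph{cf.}}
\newcommand{\eg}{\emph{e.g.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

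\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{asm}{Assumption}

\numberwithin{equation}{section}

\begin{document}

\title[Confining imaginary potentials with empty spectrum]{Schr\"odinger operators with confining imaginary potential and empty spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In every dimension $d\geq2$, we construct a positive real-analytic potential $V$ tending to $+\infty$ such that the spectrum of $-\Delta+\ii V$ is empty. Confinement by absorption therefore does not guarantee even one eigenvalue. The eigenvalues are pushed to infinity one at a time by distant multi-solitons of high order and bounded amplitude.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Schr\"odinger operator
\begin{equation}\label{H.def}
H=-\Delta+\ii V(\bx)\quad\text{in }L^2(\R^d),\qquad V\geq0,\qquad \lim_{|\bx|\to\infty}V(\bx)=+\infty,
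\end{equation}
with a continuous potential $V$. Defined through its quadratic form, $H$ has a compact resolvent and its numerical range lies in the closed first quadrant. Imaginary potentials occur in superconductivity, hydrodynamic stability and diffusion MRI, and as local models in semiclassical analysis, see \eg~\cite{Almog,ABM,Helffer}. Since $H$ is not normal, the compactness of the resolvent does not produce eigenvalues, and the first spectral question is whether there are any.

The general positive results rest on the Keldysh--Lidskii completeness theorem. If $V$ grows at least like $|\bx|^\alpha$ and $d/2+d/\alpha<2$, then the root functions of $H$ are complete. Almog and Helffer \cite{AH} combined Schatten class estimates with analytic dilation and obtained infinitely many eigenvalues for further, suitably homogeneous, operators. Beyond these methods, completeness and non-emptiness of the spectrum were posed as open problems even for explicit models, see \cite[Sec.~1]{AIM}.

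The standard example with empty spectrum is the complex Airy operator $-\partial_x^2+\ii x$, see \cite{Helffer}. Here $V$ is not bounded from below, and the spectrum is empty because it is both discrete and invariant under vertical translations. No such invariance is available for \eqref{H.def}. To our knowledge, it has remained open whether \eqref{H.def} always has an eigenvalue. The answer is negative, even for analytic potentials.

\begin{theorem}\label{thm:intro}
For every $d\geq2$, there exists an entire function $V$ on $\C^d$, positive on $\R^d$ and tending to $+\infty$ as $|\bx|\to\infty$ in $\R^d$, such that
\begin{equation*}
\sigma(-\Delta+\ii V)=\emptyset .
\end{equation*}
\end{theorem}

In the plane, $V$ can moreover approximate any given non-negative continuous function on any given disc, see Theorem~\ref{thm:main}. The construction gives no rate for the growth of $V$; by the completeness theorem, $V$ cannot grow fast if $d=2,3$. We make no claim for $d=1$.

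The mechanism is the spectral instability of non-normal operators, see \cite{Davies,TE}. Its algebraic model is the identity
\begin{equation}\label{model}
(z-z_0)(z^{n-1}+z_0z^{n-2}+\dots+z_0^{n-1})+z_0^n=z^n,\qquad |z_0|<1 .
\end{equation}
It says that an exponentially weak coupling to a suitable auxiliary system moves an eigenvalue $z_0$, together with all auxiliary eigenvalues, to the origin. As the coupling is weak, the auxiliary system can be placed arbitrarily far away. The main difficulty is to realize it by a potential whose size does not depend on $n$. Without this uniformity, the sign constraints on the potential would force ever shorter displacements.

After collecting perturbation arguments in Section~\ref{sec:pert}, we construct the auxiliary system on the line, \cf~Section~\ref{sec:line}. In Section~\ref{sec:plane}, it is attached to one selected eigenfunction of a planar operator by a waveguide. These steps use complex potentials. In Section~\ref{sec:imag}, their real parts are replaced by imaginary spikes and the procedure is iterated.

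Several ingredients are borrowed. An induction by distant perturbations was used by B\"ogli \cite{Bogli} to create eigenvalues. The multi-solitons are those of Zakharov and Shabat \cite{ZS}; the regime where the time is proportional to the order was analyzed for the nonlinear Schr\"odinger equation in \cite{BB,BBW}. We pass to Schr\"odinger operators by the complex Miura map \cite{Miura,Wadati}, and we use the vanishing lemma \cite{Zhou}, the differential equation in the spectral parameter \cite{FN} and the conjugation by Blaschke factors \cite{DKKZ}. The real potential generated by spikes is a variant of the ``strange term'' of \cite{CM,RT}. The versions needed here are proved below.

\subsection{Notations}
Points of $\R^2$ are written as $\bx=(x,y)$, and $H(Q):=-\Delta+Q$ acts in $L^2(\R^2)$. Unless stated otherwise, potentials are complex, measurable and bounded. Eigenvalues are counted with algebraic multiplicities, and $N(Q,\Lambda)$ is the number of eigenvalues of $H(Q)$ in $\Lambda$. We put $\Cq:=\{\Re z\geq0,\ \Im z\geq0\}$. The Pauli matrices are $\sigma_2$, $\sigma_3$, and $e_2:=(0,1)^t$. A function is holomorphic on a closed set if it is so in a neighborhood. The relation $a\ls b$ means $a\leq Cb$ with an inessential constant $C$.

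\section{Distant perturbations}\label{sec:pert}

Two standard facts are used repeatedly. The first is unique continuation: a solution of $\Delta u=Qu$ in $\R^2$ that vanishes on an open set is zero, see \eg~\cite{JK}. The second is the operator Rouch\'e theorem \cite{GS}: if holomorphic families of the form identity plus compact converge uniformly on a closed disc and the limit is invertible on its boundary, then the total multiplicity of the points of non-invertibility is eventually that of the limit.

\begin{lemma}\label{lem:high}
Let $\eta,t>0$. There is a function $\epsilon(z)$, tending to $0$ as $|z|\to\infty$, such that for $|\Im z|\geq\eta$ and $0\leq m\in L^1\cap L^\infty$,
\begin{equation*}
\|m^{\frac12}(-\Delta-z)^{-1}\|^2\leq\frac1\eta\sup_{\bx}\int_{|\bx'-\bx|\leq t}m(\bx')\,\dd\bx'+\epsilon(z)\|m\|_1 .
\end{equation*}
\end{lemma}

\begin{proof}
The convolution kernel of $|-\Delta-z|^{-2}$ is $\frac1{4\pi}\int_0^\infty J_0(\sqrt\tau|\bx|)|\tau-z|^{-2}\dd\tau$. It is bounded by $1/(4\eta)$. It tends to zero uniformly in $|\bx|\geq t$ as $|z|\to\infty$, since $J_0$ vanishes at infinity and the contribution of any bounded $\tau$-interval tends to zero. Apply the Schur test to $m^{1/2}|-\Delta-z|^{-2}m^{1/2}$.
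\end{proof}

\begin{lemma}\label{lem:comp}
Let $(H(Q)-\la)^{-1}$ be uniformly bounded on a closed set $\Lambda$ and let $K$ be compact. Then $\|\one_K(H(Q)-\la)^{-1}\|\to0$ as $\la\to\infty$ in $\Lambda$. If $P$ is a bounded operator and the functions $f_j$ are uniformly bounded and tend to zero a.e., then
\begin{equation*}
\sup_{\la\in\Lambda}\|\one_K(H(Q)-\la)^{-1}Pf_j\|\to0 .
\end{equation*}
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:high} and the resolvent identity, taking $z$ with $|z-\la|\leq1$ and $|\Im z|\geq1$. Hence the compact operators $\one_K(H(Q)-\la)^{-1}P$, $\la\in\Lambda$, form a precompact set. The second claim follows since $\overline{f_j}\to0$ strongly.
\end{proof}

In particular, let $Q$ be equal to a constant $E$ outside a compact set. By the analytic Fredholm theorem, in any closed set at a positive distance from $E+[0,\infty)$, the spectrum of $H(Q)$ consists of finitely many eigenvalues of finite multiplicity.

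For a closed $\Lambda\subset\C$, we call $Q$ \emph{$\Lambda$-regular} if $\sigma(H(Q))\cap\Lambda$ is a finite subset of the interior of $\Lambda$ and, for some compactly supported potential $w$,
\begin{equation}\label{reg}
\sup_{\la\in\Lambda}\|(H(Q+w)-\la)^{-1}\|<\infty .
\end{equation}
We say that $Q_j\to Q$ \emph{tamely} on $\Lambda$ if the $Q_j$ are uniformly bounded, converge to $Q$ a.e., and \eqref{reg} holds for $Q$ and for all $Q_j$ with large $j$, with a common $w$ and a common bound.

\begin{lemma}\label{lem:stab}
Let $Q$ be $\Lambda$-regular and let $Q_j\to Q$ tamely on $\Lambda$. Then $Q_j$ is $\Lambda$-regular for large $j$, the eigenvalues of $H(Q_j)$ in $\Lambda$ converge with multiplicities to those of $H(Q)$, and the corresponding Riesz projections converge strongly.
\end{lemma}

\begin{proof}
With $L_j=H(Q_j+w)$ and $L=H(Q+w)$, we have
\begin{equation*}
H(Q_j)-\la=\big(1-w(L_j-\la)^{-1}\big)(L_j-\la).
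\end{equation*}
By the resolvent identity and Lemma~\ref{lem:comp}, the first factor converges in norm to $1-w(L-\la)^{-1}$, uniformly on $\Lambda$. The limit tends to $1$ at infinity, so its inverse is uniformly bounded on $\Lambda$ outside small discs around the eigenvalues of $H(Q)$. In these discs we apply the Rouch\'e theorem. On their boundaries the resolvents of $H(Q_j)$ are uniformly bounded and therefore converge strongly.
\end{proof}

\begin{lemma}\label{lem:back}
Let $\Gamma$ be a closed convex set with $\Gamma+[0,\infty)\subset\Gamma$ and $\dist(\Gamma,\Lambda)>0$. Let $E\in\Gamma$ and let $Q$ take values in $\Gamma$ outside a compact set $K$. Then $Q\one_{|\bx|\leq R}+E\one_{|\bx|>R}\to Q$ tamely on $\Lambda$ as $R\to\infty$.
\end{lemma}

\begin{proof}
After adding $w=(E-Q)\one_K$, all numerical ranges lie in $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:simple}
Let $Q$ be $\Lambda$-regular and let $O\subset\R^2$ be an open disc. There are potentials $w$, vanishing outside $O$ and with $\|w\|_\infty$ arbitrarily small, such that all eigenvalues of $H(Q+w)$ in $\Lambda$ are simple.
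\end{lemma}

\begin{proof}
Small perturbations preserve $N(Q,\Lambda)$ and do not decrease the number of distinct eigenvalues. So it suffices to split one multiple eigenvalue $\la_0$. Suppose that no small $w$ splits it. Let $(\la_0-\la)^{-p}C$ be the leading Laurent term of the resolvent. The operator $C\neq0$ has finite rank, and its kernel is continuous, symmetric and solves the eigenvalue equation in each variable. We claim that $wC$ has no non-zero eigenvalue, for every $w$ vanishing outside $O$.

Let $p\geq2$. As $t\to0+$, locally uniformly in $z\neq0$,
\begin{equation*}
1+tw(H(Q)-\la_0+t^{1/p}z)^{-1}\to1+z^{-p}wC .
\end{equation*}
By the Rouch\'e theorem, a non-zero eigenvalue of $wC$ would give $p$ distinct eigenvalues of $H(Q+tw)$ near $\la_0$.

Let $p=1$, so that $C$ is the Riesz projection. By first order perturbation theory, $CwC$ has only one eigenvalue on $\Ran C$. This persists when $w$ tends to the Dirac mass at $\bx\in O$. The limit has rank at most $1<\dim\Ran C$, so its eigenvalue and its trace $C(\bx,\bx)$ vanish. Thus $\tr(wC)=0$ for all $w$, and the claim follows.

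Consequently $\tr(wC)^2=\iint w(\bx)w(\bx')C(\bx,\bx')^2=0$ for all $w$. By polarization, $C=0$ on $O\times O$. Unique continuation gives $C=0$, a contradiction.
\end{proof}

\section{Absorption of a pole on the line}\label{sec:line}

We fix $r_1\in(0,\frac1{10}]$ and put $k_*:=-1+2\ii$ and $Z:=\{k_*,-\overline{k_*}\}$. For $0<r<r_1/10$, let
\begin{equation*}
\cA:=\{r/10\leq|k-k_*|\leq r_1\},\qquad
\cE:=\{\Im k>0,\ |k|\geq1,\ \dist(k,Z)\geq r_1/2\}.
\end{equation*}

\subsection{The main result on the line}

The function $\rho$ below will be the reflection coefficient of the system whose eigenvalue is to be removed.

\begin{asm}\label{asm:rho}
The function $\rho(k)-\gamma/(k-k_0)$ is holomorphic on $|k-k_*|\leq r_1$, where $\gamma\neq0$ and $r/2\leq|k_0-k_*|\leq2r$.
\end{asm}

\begin{theorem}\label{thm:line}
There exist $r\in(0,r_1/10)$ and $A>0$, depending only on $r_1$, with the following property. Let Assumption~\ref{asm:rho} hold. Then, for all large $n$, there are numbers $X_n\to\infty$ and exponentially decaying potentials $q_n$ on $\R$, with $\|q_n\|_\infty\leq A$ and $q_n=0$ on $(-\infty,X_n)$, such that for $k\in\cA\cup\cE$ the equation $-f''+q_nf=k^2f$ has a non-trivial solution, decaying exponentially at $+\infty$, with
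\begin{equation*}
f(x)=a_n(k)e^{\ii kx}+b_n(k)e^{-\ii kx},\qquad x<X_n,
\end{equation*}
where the coefficients satisfy:
\begin{enumerate}[(i)]
\item on $\cE$, we have $a_n\neq0$ and $e^{-2\ii kX_n}b_n/a_n\to0$ uniformly;
\item on $\cA$, they are holomorphic, $|a_n|+|b_n|\leq e^{4X_n}$, and
\begin{equation*}
(k-k_0)(a_n-\rho b_n)\to1\quad\text{uniformly}.
\end{equation*}
\end{enumerate}
\end{theorem}

The last relation is the counterpart of \eqref{model}. What matters later is that $r$ and $A$ do not depend on $\rho$, however small $\gamma$ may be.

\subsection{Strategy and technical lemmas}

The potential $q_n$ consists of a truncated multi-soliton, which matches the pole of $\rho$, and of an exponentially small step function, which matches its regular part.

In this section, $C$ and the constants in $\BigO$ depend only on $r_1$, and all estimates hold for $n\geq n_0(r,\rho)$. We write $F\preceq G$ if $|F|\leq C^nG$. Define
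\begin{equation*}
X:=\frac n{20}\log\frac1r,\qquad h:=e^{-X},\qquad\text{so that}\quad r^n=h^{20}.
\end{equation*}
If $r$ is small enough, then $F\preceq h$ implies $F\to0$. We use this finitely many times, and this determines $r$.

Let
\begin{equation*}
B_0(k):=\frac{(k-k_0)(k+\overline{k_0})}{(k-\overline{k_0})(k+k_0)},
\end{equation*}
and let $B_*$ be the same product with $k_*$ in place of $k_0$. For $x\in\R$, put
\begin{equation*}
R_x(k):=c\,e^{2\ii k(\xi-x)+2\ii nk^3}B_0(k)^{-1}B_*(k)^{-n},
\end{equation*}
where $\xi\in\R$ and $c\in[e^{-9},e^9]$ are chosen so that
\begin{equation}\label{match}
\ii\gamma cB_0'(k_0)e^{2\ii k_0\xi+2\ii nk_0^3}=B_*(k_0)^n .
\end{equation}
This is possible: match the moduli with $c=1$, shift $\xi$ by at most $2$ to match the arguments, and adjust $c$. Since $|B_*(k_0)|$ is comparable to $r$ and $\Im k_0=2+\BigO(r)$, we have
\begin{equation}\label{xi}
\xi=5X+\BigO(n).
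\end{equation}
With the notation $F^*(k):=\overline{F(\bar k)}$, we also have $R_xR_x^*=c^2$ and $R_x^*(-k)=R_x(k)$.

\begin{lemma}\label{lem:sol}
For every $x\in\R$, there is a unique rational $2\times2$ matrix $M(x,\cdot)$, with $M(x,\infty)=I$ and poles only in $Z\cup\overline Z$, such that
\begin{equation}\label{poles}
M\mat1{-R_x}01\text{ is holomorphic at }Z,\qquad M\mat10{R_x^*}1\text{ is holomorphic at }\overline Z .
\end{equation}
It satisfies $\det M=1$ and
\begin{equation}\label{sym}
M(k)=\overline{M(-\bar k)}=\sigma_2\overline{M(\bar k)}\sigma_2;
\end{equation}
in particular, it is unitary for real $k$. There is a smooth real function $u$ such that $\Psi=Me^{-\ii kx\sigma_3}$ satisfies
\begin{equation}\label{ZS}
\partial_x\Psi=\mat{-\ii k}{u}{-u}{\ii k}\Psi,
\end{equation}
and, as $k\to\infty$,
\begin{equation}\label{expand}
(M\sigma_3M^{-1})_{12}=\frac{\ii u}k-\frac{u'}{2k^2}+\dots
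\end{equation}
\end{lemma}

\begin{proof}
For a row $(\mu_1,\mu_2)$ of $M$, the conditions \eqref{poles} form a square linear system for the principal parts of $\mu_2$ at $Z$ and of $\mu_1$ at $\overline Z$. For a solution vanishing at infinity, $\mu_1\mu_1^*+\mu_2\mu_2^*$ has no poles in the upper half-plane, because the singular terms $\mp R_x\mu_1\mu_2^*$ cancel. Its integral over $\R$ is therefore zero, so $\mu_1=\mu_2=0$. This gives existence, uniqueness and smoothness in $x$. The determinant has no poles, so it equals $1$, and \eqref{sym} follows from uniqueness.

In terms of $\Psi$, the triangular factors in \eqref{poles} do not depend on $x$. Hence $(\partial_x\Psi)\Psi^{-1}$ is entire. Writing $M=I+M_1/k+\dots$, we find that it equals $-\ii k\sigma_3+U$ with $U=\ii[\sigma_3,M_1]$. By \eqref{sym}, $U$ is real and antisymmetric, which is \eqref{ZS}. Finally, $Y=M\sigma_3M^{-1}=\sigma_3+\ii U/k+\dots$ solves $\partial_xY=[-\ii k\sigma_3+U,Y]$, and the terms of order $k^{-1}$ give \eqref{expand}.
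\end{proof}

We denote the columns of $M$ by $m_1$, $m_2$. If $(v_1,v_2)^t$ solves \eqref{ZS}, then a direct calculation shows that $f=v_1+\ii v_2$ satisfies
\begin{equation}\label{Miura}
f'=-\ii k(v_1-\ii v_2)-\ii uf,\qquad -f''-(u^2+\ii u')f=k^2f .
\end{equation}

The next lemma is the source of the uniform bound $A$, and the reason for the cubic term in $R_x$.

\begin{lemma}\label{lem:amp}
For all $x\in\R$, we have $|u(x)|+|u'(x)|\leq C(1+|x-\xi|/n)$.
\end{lemma}

\begin{proof}
Consider the logarithmic $k$-derivative of $MR_x^{\sigma_3/2}$, that is,
\begin{equation*}
L:=(\partial_kM)M^{-1}+\Big(3\ii nk^2+\ii(\xi-x)-\frac{B_0'}{2B_0}-\frac{nB_*'}{2B_*}\Big)M\sigma_3M^{-1}.
\end{equation*}
Replacing $M$ by either product in \eqref{poles} multiplies $MR_x^{\sigma_3/2}$ on the right by a constant matrix, so it does not change $L$. Thus $L$ is rational, with at most simple poles at the eight points $\pm k_*,\pm\overline{k_*},\pm k_0,\pm\overline{k_0}$. By \eqref{expand}, the polynomial part of $L_{12}$ is
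\begin{equation}\label{polpart}
3\ii n(\ii uk-u'/2).
\end{equation}

The entries of $M$ are bounded by $1$ on $\R$. By the maximum principle, the entries of $m_1$ and $B_*^nm_2$ are bounded by $1$ in the upper half-plane. Together with \eqref{sym}, this gives $\|M\|\leq C$ for $|\Im k|\leq1/n$. The Cauchy estimate yields $\|\partial_kM\|\leq Cn$ on $\R$, so $\|L\|\leq C(n+|x-\xi|)$ on $[-1,1]$.

Multiplied by the monic polynomial with the eight roots above, $L_{12}$ becomes a polynomial of degree at most $9$. Its coefficients are controlled by its supremum on $[-1,1]$. Hence the coefficients of \eqref{polpart} are $\BigO(n+|x-\xi|)$.
\end{proof}

\begin{lemma}\label{lem:small}
Let a matrix $N^-$ be holomorphic on $\{\dist(k,Z\cup\overline Z)\geq r_1/2\}$ with $N^-(\infty)=I$, and let $N^+$ be holomorphic on $\{\dist(k,Z\cup\overline Z)\leq r_1\}$. Suppose that $N^+=N^-J$ and $\|J-I\|\leq t$ on the four common annuli. If $t\leq t_0(r_1)$, then $\|N^\pm-I\|\leq Ct$.
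\end{lemma}

\begin{proof}
The functions $N^+-I$ and $I-N^-$ are the two parts of the Laurent decomposition of $N^-(J-I)$. By the Cauchy formula and the maximum principle, this decomposition is bounded in the supremum norm. Thus $\sup\|N^\pm-I\|\leq Ct\sup\|N^-\|$, and the claim follows.
\end{proof}

In both applications, $N^-$ has the symmetries \eqref{sym}. It then suffices to define $N^+$ in the disc around $k_*$ and to extend it by these symmetries.

\begin{lemma}\label{lem:tail}
As $x\to+\infty$, the functions $u$ and $u'$ decay exponentially, and $m_2(x,k)$ stays bounded for each $k\notin Z$ with $\Im k>0$. Moreover, $|u|+|u'|\leq C\log(1/r)$ on $[X,\infty)$.
\end{lemma}

\begin{proof}
Take
\begin{equation*}
N^-=MB_*^{-n\sigma_3},\qquad N^+=N^-\mat10{-R_x^{-1}B_*^{-2n}}1 .
\end{equation*}
The columns of $N^+$ are $-(R_xB_*^n)^{-1}(m_2-R_xm_1)$ and $B_*^nm_2$, which are holomorphic in the disc around $k_*$. For $x\geq\xi+Cn$, Lemma~\ref{lem:small} applies with $t=t_0e^{-2(x-\xi-Cn)}$. This bounds $m_2$. As $M\sigma_3M^{-1}=N^-\sigma_3(N^-)^{-1}$, it also gives $|u|+|u'|\leq Ct$ by \eqref{expand}. On $[X,\xi+Cn]$ we use Lemma~\ref{lem:amp} and \eqref{xi}.
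\end{proof}

\subsection{The proof of Theorem~\ref{thm:line}}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Let $X_n:=X-n$. We set $q_n:=-u^2-\ii u'$ on $(X,\infty)$, $q_n:=g$ on $(X_n,X)$ with $g$ chosen below, and $q_n:=0$ elsewhere. For $x\geq X$, let $f$ correspond by \eqref{Miura} to $v=-\ii B_0m_2e^{\ii k(x-X)}$, and extend it to $\R$ as a solution. It decays at $+\infty$ by Lemma~\ref{lem:tail}. With $s=x-X$, define $\alpha(x)$, $\beta(x)$ by
\begin{equation*}
f=\alpha e^{-\ii ks}+\beta e^{\ii ks},\qquad f'=-\ii k\alpha e^{-\ii ks}+\ii k\beta e^{\ii ks}.
\end{equation*}
On $(X_n,X)$ they satisfy
\begin{equation}\label{varpar}
\alpha'=-\frac g{2\ii k}(\alpha+\beta e^{2\ii ks}),\qquad \beta'=\frac g{2\ii k}(\alpha e^{-2\ii ks}+\beta).
\end{equation}
The solution in the theorem is $e^{\ii kX}f/(k-k_0)$. It is holomorphic in $k\in\cA$ as $B_0(k_0)=0$, and non-trivial as $\det M=1$. Its coefficients are
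\begin{equation}\label{ab}
a_n=\frac{\beta(X_n)}{k-k_0},\qquad b_n=\frac{e^{2\ii kX}\alpha(X_n)}{k-k_0}.
\end{equation}

\emph{Step 1: the data at $x=X$.} Put
\begin{equation*}
\rho_X:=e^{2\ii kX}\rho,\qquad \varpi:=\frac{\gamma e^{2\ii k_0X}}{k-k_0},\qquad \Gamma:=-\ii R_XB_0^2 .
\end{equation*}
In the disc $|k-k_*|\leq r_1$ we have $\Im k\geq1.9$. So, by \eqref{xi},
\begin{equation}\label{sizes}
\Gamma\preceq|k-k_*|^{-n}h^{15.2},\qquad \rho_X,\ \varpi\preceq h^{3.8},
\end{equation}
the latter for $|k-k_*|=r/10$ and for $r_1/2\leq|k-k_*|\leq r_1$. At $x=X$, take
\begin{equation*}
N^-=MB_0^{-\sigma_3},\qquad N^+=N^-\mat1{-R_XB_0^2}01\mat10{\ii\varpi}1 .
\end{equation*}
The second column of $N^+$ is $n_2=B_0(m_2-R_Xm_1)$, which is holomorphic in the disc. The first one is
\begin{equation*}
B_0^{-1}m_1+\ii\varpi n_2=(1-\ii\varpi R_XB_0^2)B_0^{-1}m_1+\ii\varpi B_0m_2 .
\end{equation*}
The left side is holomorphic at $k_*$, and the right side is holomorphic at $k_0$ by \eqref{match}. Lemma~\ref{lem:small} gives $N^\pm-I\preceq h^{3.8}$, and hence $u(X)\preceq h^{3.8}$.

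By \eqref{Miura}, at $x=X$ we have
\begin{equation*}
\binom\alpha\beta=\Theta v,\qquad \Theta:=\left(I+\frac{u(X)}{2k}\mat11{-1}{-1}\right)\diag(1,\ii).
\end{equation*}
On $\cE$ we have $v=-\ii N^-e_2$, and therefore
\begin{equation}\label{data.out}
(\alpha(X),\beta(X))^t-e_2\preceq h^{3.8}.
\end{equation}
In the disc we have $v=N^+\big(-\ii e_2+\Gamma(1,-\ii\varpi)^t\big)$, and therefore
\begin{equation}\label{data.in}
\binom{\alpha(X)}{\beta(X)}=S\left(e_2+\Gamma\binom1\varpi\right),\qquad S:=\Theta N^+\diag(1,-\ii).
\end{equation}
The matrix $S$ is holomorphic in the disc and $S-I\preceq h^{3.8}$.

\emph{Step 2: the choice of $g$.} The function $\phi:=\rho_X-\varpi-S_{21}$ is holomorphic in the disc. By the maximum principle, $\phi\preceq h^{3.8}$ there. Let $g=g_j$ on $(X-j-1,X-j)$ for $0\leq j<n$, and let $T(k)$ be the transfer matrix of \eqref{varpar} from $X$ to $X_n$. The part of $T_{21}$ that is linear in $g$ equals
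\begin{equation*}
T_{21}^{(1)}=-\frac1{2\ii k}\int_{-n}^0g(X+s)e^{-2\ii ks}\dd s=\frac{z-1}{4k^2}\sum_{j<n}g_jz^j,\qquad z:=e^{2\ii k}.
\end{equation*}
The variable $z$ is a holomorphic coordinate on the disc, with $|z|<1/2$. We let $\sum g_jz^j$ be the Taylor polynomial of degree $n-1$ of $4k^2\phi/(z-1)$ at $z=e^{2\ii k_*}$. The Cauchy estimates give $g\preceq h^{3.8}$. With Lemma~\ref{lem:tail}, this proves $\|q_n\|_\infty\leq A:=C\log^2(1/r)$.

The difference $T_{21}^{(1)}-\phi$ is $\preceq h^{3.8}$ in the disc and vanishes to order $n$ at $k_*$, so it is $\preceq|k-k_*|^nh^{3.8}$. The terms of $T$ of order at least two in $g$ sum to $\preceq h^{7.6}$. Thus $D:=TS-I$ satisfies
\begin{equation}\label{D}
D\preceq h^{3.8},\qquad D_{21}+\varpi-\rho_X\preceq|k-k_*|^nh^{3.8}+h^{7.6}.
\end{equation}

\emph{Step 3: the proof of (ii).} The function $F:=(k-k_0)(a_n-\rho b_n)$ is holomorphic on $\cA$. By \eqref{ab} and \eqref{data.in},
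\begin{equation*}
F-1=D_{22}-\rho_XD_{12}+\Gamma\big(D_{21}+\varpi-\rho_X\big)+\Gamma\big(\varpi D_{22}-\rho_XD_{11}-\rho_X\varpi D_{12}\big).
\end{equation*}
On $\partial\cA$, \eqref{sizes} and $r^n=h^{20}$ give $\Gamma\preceq h^{-4.8}$. Using \eqref{sizes} and \eqref{D}, we obtain there
\begin{equation*}
F-1\preceq h^{3.8}+h^{19}+h^{2.8}.
\end{equation*}
Likewise $\alpha(X_n)\preceq h^{-4.8}$, so $b_n\preceq h^{-1}$ and $a_n=\rho b_n+F/(k-k_0)\preceq h^{-1}$ on $\partial\cA$. For small $r$, this gives $|a_n|+|b_n|\leq e^{2X}\leq e^{4X_n}$. The maximum principle extends these estimates to $\cA$.

\emph{Step 4: the proof of (i).} By \eqref{varpar}, the ratio $w=e^{-2\ii ks}\alpha/\beta$ satisfies
\begin{equation*}
w'=-2\ii kw-\frac g{2\ii k}(1+w)^2,\qquad \beta'=\frac g{2\ii k}(1+w)\beta .
\end{equation*}
For $k\in\cE$ and $x<X$, it follows that $|w(x)|\leq|w(X)|+\int_x^X|g|(1+|w|)^2$. By \eqref{data.out} and a continuity argument, $\beta\neq0$ and $w\preceq h^{3.8}$ on $[X_n,X]$. Since $w(X_n)=e^{-2\ii kX_n}b_n/a_n$, this is (i).
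\end{proof}

\section{Removal of an eigenvalue in the plane}\label{sec:plane}

\subsection{The main result for complex potentials}

For $\vartheta\in(0,1]$, we use the sector
\begin{equation*}
\Sigma:=\{z\in\C:\ \Im z\geq0,\ \Re z+\vartheta\Im z\geq0\}\supset\Cq .
\end{equation*}

\begin{theorem}\label{thm:push}
There exist $\delta,A_0>0$, depending only on $\vartheta$, with the following property. Let $Q=\ii M$ outside a compact set, let $T<M$, and let $\Lambda\subset\{\Im\la\leq T\}$ be closed. Let $\la_0\in\Lambda$ be an eigenvalue of $H(Q)$, and let $\varkappa>0$ be such that
\begin{equation*}
\dist(\Lambda,\ \la_0+\ii\varkappa\delta+\Sigma)>0 .
\end{equation*}
Then, for all $R,\eps>0$, there is a potential $\widetilde Q$, equal to $Q$ for $|\bx|\leq R$ and to $\ii M$ outside a compact set, such that
\begin{enumerate}[(a)]
\item at every point, $\widetilde Q=Q$ or $\widetilde Q\in\la_0-\varkappa A_0(1+\ii)+\Cq$;
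\item $N(\widetilde Q,\Lambda)<N(Q,\Lambda)$, and every eigenvalue of $H(\widetilde Q)$ in $\Lambda$ lies within $\eps$ of an eigenvalue of $H(Q)$ in $\Lambda$.
\end{enumerate}
\end{theorem}

\subsection{Strategy and technical lemmas}

We build a waveguide that passes far from the origin and whose guided mode couples to only one of the nearby eigenvalues. The potential $q_n$ is then placed far down this waveguide.

By scaling, we assume $\varkappa=1$. Replacing $\Lambda$ by a small closed neighborhood containing no further eigenvalues, and increasing $T$ slightly, we assume that $Q$ is $\Lambda$-regular. Take $r_1:=\vartheta/10$, let $r$ and $A$ be as in Theorem~\ref{thm:line}, and set
\begin{equation*}
\delta:=r,\qquad \Sigma_0:=\la_0+\ii\delta+\Sigma .
\end{equation*}
Let $\hat k$ be determined by $|k_*-\hat k|=r$ and $\arg(k_*(k_*-\hat k))=\pi/4$. We parametrize
\begin{equation*}
\la=\mu+k^2,\qquad \Im k\geq0,\qquad \mu:=\la_0-\hat k^2 .
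\end{equation*}
The number $\la-\la_0=k^2-\hat k^2$ is located as follows.
\begin{itemize}
\item If $|k-k_*|\leq r/10$, its modulus exceeds $3r$ and its argument is within $0.2$ of $\pi/4$.
\item If $|k+\overline{k_*}|\leq r_1/2$, it is within $3r_1$ of $8\ii$.
\item If $|k|\leq1$, it is within $2$ of $3+4\ii$.
\end{itemize}
In all three cases $\la\in\Sigma_0$. Hence $\mu+\Sigma\subset\Sigma_0$, and
\begin{equation}\label{cover}
\la\in\Lambda\quad\Longrightarrow\quad k\text{ lies in the interior of }\cA\text{ or in the interior of }\cE .
\end{equation}

Next, let $\omega:=\Omega+\ii$ and $E:=\mu+\omega^2$, where $\Omega\geq2A$ is a large constant depending only on $\vartheta$. Let
\begin{equation*}
\cD:=\{\mu+k^2:\ |k-k_*|\leq r_2\},
\end{equation*}
with $r_2\in(r_1,2r_1)$ chosen later. For large $\Omega$, the disc of radius $\Omega$ around $E$ lies in $\Sigma_0$, and
\begin{equation}\label{Omega}
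\dist(\Lambda\cup\cD,E+\Sigma)\geq\Omega,\qquad \Re(E-\la)\geq26\quad\text{for }\la\in\cD .
\end{equation}
The waveguide along the line $y=Y$ and its guided mode are
\begin{equation*}
p(y):=-2\omega^2\sech^2\omega(y-Y),\qquad \varphi(y):=\tfrac12e^{\omega Y}\sech\omega(y-Y).
\end{equation*}
As $Y\to\infty$, we have $p\to0$ and $\varphi\to e^{\omega y}$ locally uniformly. We use these limits as the definitions for $Y=\infty$. Put $\Phi_k(\bx):=e^{-\ii kx}\varphi(y)$ and, for finite $Y$, $\Pi f:=\varphi\int\varphi f\,\dd y/\int\varphi^2\dd y$.

\begin{lemma}\label{lem:guide}
Let $\la\in\Lambda\cup\cD$, and let $q=q(x)$ take values within distance $A$ of $\Sigma$. The operator $H(E+p+q)-\la$ commutes with $\Pi$ and acts as $-\partial_x^2+q-k^2$ on $\Ran\Pi$. On $\Ran(1-\Pi)$ it has an inverse. Extended by zero on $\Ran\Pi$, this inverse $G_q^\perp$ satisfies $\|G_q^\perp\|\leq C/\Omega$ with an absolute constant $C$.

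Moreover, let $K$ be compact, let $\|q_n\|_\infty\leq A$ and $q_n=0$ for $x<X_n$, where $X_n\to\infty$. Then $F_n:=\one_K(G_{q_n}^\perp-G_0^\perp)$ tends to zero in norm, uniformly on $\Lambda$, and its Hilbert--Schmidt norm is $\ls e^{-5X_n}$ on $\cD$.
\end{lemma}

\begin{proof}
The operators $D_\pm:=\pm\partial_y+\omega\tanh\omega(y-Y)$ satisfy
\begin{equation*}
D_-D_+=-\partial_y^2+p+\omega^2,\qquad D_+D_-=-\partial_y^2+\omega^2,\qquad D_+\varphi=0 .
\end{equation*}
The operators $U:=D_-(\omega-\partial_y)^{-1}$ and $U^\sharp:=(\omega+\partial_y)^{-1}D_+$ are bounded on $L^2$ uniformly in $\Omega\geq2$, and they preserve $H^2$. We have $U^\sharp U=1$, $\ker U^\sharp=\Ran\Pi$ and $\Pi U=0$, so $UU^\sharp=1-\Pi$. Also $(-\partial_y^2+p)U=-U\partial_y^2$. Hence
\begin{equation*}
G_q^\perp=U(H(E+q)-\la)^{-1}U^\sharp,
\end{equation*}
and the norm bound follows from \eqref{Omega} by the numerical range.

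We have $F_n=-\one_KG_0^\perp q_nG_{q_n}^\perp$ and $G_0^\perp=(H(E+p)-\la)^{-1}(1-\Pi)$. The convergence on $\Lambda$ thus follows from Lemma~\ref{lem:comp}. On $\cD$, the Fourier transform and \eqref{Omega} show that $e^{-5x}(H(E)-\la)^{-1}e^{5x}$ is bounded from $L^2$ to $H^2$. As $U$ and $U^\sharp$ commute with functions of $x$, the operator $\one_KG_0^\perp e^{5x}$ is Hilbert--Schmidt. This gives the last claim.
\end{proof}

The following lemma hides all but one of the eigenvalues in $\cD$ from the guided mode.

\begin{lemma}\label{lem:select}
Let $v$ vanish for $|\bx|>R$, and let $E+v$ be $\Lambda$-regular and $\cD$-regular. Suppose that the eigenvalues $\la_j=\mu+k_j^2$, $0\leq j\leq m$, of $H(E+v)$ in $\cD$ are simple. Then there are $Y<\infty$ and a potential $w$, compactly supported in $|\bx|>R$ and with $\|w\|_\infty\leq1$, such that
\begin{equation*}
W:=v+w-p\one_{|\bx|\leq R}
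\end{equation*}
has the following properties. The potential $E+p+W$ is $\Lambda$-regular and $\cD$-regular, and its eigenvalues in these sets are as close as we wish to those of $H(E+v)$. The perturbed $k_j$ and the corresponding eigenfunctions $\psi_j$ satisfy
\begin{equation}\label{select}
I_j:=\int W\Phi_{k_j}\psi_j\,\dd\bx\neq0\quad\Longleftrightarrow\quad j=0 .
\end{equation}
\end{lemma}

\begin{proof}
We start with $Y=\infty$. Then $\Phi_{k_j}=e^{\zeta_j\cdot\bx}$ with $\zeta_j:=(-\ii k_j,\omega)$. The kernel of $G_j:=(H(E)-\la_j)^{-1}$ is $K_0(\nu_j|\bx-\bx'|)/2\pi$, where $\nu_j:=(\omega^2-k_j^2)^{1/2}$. For a unit vector $\theta$ and $|\bx|\leq1$, the asymptotics of $K_0$ gives, as $s\to\infty$,
\begin{equation}\label{far}
-(G_jv\psi_j)(s\theta+\bx)=s^{-\frac12}e^{-\nu_js}\big(f_j(\theta)e^{-\nu_j\theta\cdot\bx}+o(1)\big),
\end{equation}
where $f_j(\theta):=-(8\pi\nu_j)^{-1/2}\int e^{\nu_j\theta\cdot\bx}v\psi_j\,\dd\bx$. The analytic function $f_j$ is not identically zero. Otherwise, by the addition theorem for $K_0$, the eigenfunction $\psi_j=-G_jv\psi_j$ would vanish for $|\bx|>R$.

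For $\theta=(2/\Omega,(1-4/\Omega^2)^{1/2})$, expansion in $1/\Omega$ yields
\begin{equation}\label{growth}
2\Omega\Re(\zeta_j\cdot\theta-\nu_j)=(\Re k_j)^2-(\Im k_j-2)^2+\BigO(1/\Omega)>0,
\end{equation}
since $|k_j-k_*|\leq1/5$. We change $\theta$ slightly, keeping these inequalities, so that all $f_j(\theta)\neq0$. The vectors $\zeta_j-\nu_j\theta$ have distinct components orthogonal to $\theta$. So there are potentials $w_i$, supported in the unit disc, with $\int w_ie^{(\zeta_j-\nu_j\theta)\cdot\bx}\dd\bx=\delta_{ij}$. For $z\in\C^{m+1}$ with $|z|\leq\eta$ and $\eta$ small, take
\begin{equation*}
w:=w^z(\cdot-s\theta),\qquad w^z:=\sum_iz_iw_i .
\end{equation*}

As $s\to\infty$, we have $E+v+w\to E+v$ tamely on $\Lambda$ and on $\cD$, along any choice of $z$; indeed, \eqref{reg} holds after subtracting $v$. We normalize the perturbed eigenfunctions by applying the Riesz projections to the original ones. By Lemma~\ref{lem:stab}, the eigenvalues and eigenfunctions converge uniformly in $z$. Thus \eqref{far} persists, with the perturbed $G_j$, $\psi_j$, $\nu_j$ and the original $f_j$. The perturbed eigenfunction is $(1+G_jw)^{-1}(-G_jv\psi_j)$.

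Multiply $I_j$ by the non-zero factor $s^{1/2}e^{-s(\zeta_j\cdot\theta-\nu_j)}$, evaluated at the perturbed eigenvalue. The contribution of $v$ to $I_j$ is bounded, so it disappears in the limit by \eqref{growth}. The product therefore converges, uniformly in $z$, to
\begin{equation*}
f_j(\theta)\int e^{\zeta_j\cdot\bx}\,w^z(1+G_jw^z)^{-1}e^{-\nu_j\theta\cdot\bx}\,\dd\bx=f_j(\theta)z_j+\BigO(|z|^2),
\end{equation*}
where the inverse is taken on the unit disc. For small $\eta$ and then small $t>0$, this map of the ball $|z|\leq\eta$ has Brouwer degree one with respect to $(t,0,\dots,0)$. The same holds for the normalized map $z\mapsto(I_j)_j$ with a large $s$, which we now fix.

Finally, $E+p+W\to E+v+w$ tamely as $Y\to\infty$. Indeed, the bound for the resolvent of $H(E+p)$ does not depend on $Y$, and $p\one_{|\bx|\leq R}\to0$ uniformly. By Lemma~\ref{lem:stab}, the continuous functions $I_j$ converge uniformly in $z$. So, with the same normalizing factors, the value $(t,0,\dots,0)$ is attained for all large $Y$.
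\end{proof}

\subsection{The proof of Theorem~\ref{thm:push}}

\begin{proof}[Proof of Theorem~\ref{thm:push}]
In Steps 1 and 4, Lemma~\ref{lem:stab} ensures that $\Lambda$-regularity is kept and that the eigenvalues in $\Lambda$ move as little as we wish.

\emph{Step 1: preparation.} Let $E_1:=\la_0+\ii t$, with $t$ so large that $E_1\in\Sigma_0$ and $\Im E_1\geq M$. By Lemma~\ref{lem:back} with $\Gamma=\{\Im\la\geq M\}$, we replace $\ii M$ by $E_1$ far away. By the same lemma with $\Gamma=\Sigma_0$, we replace $E_1$ by $E$ still farther away. Choose $r_2$ so that there is no eigenvalue on $\partial\cD$. Make the eigenvalues in $\cD$ simple by Lemma~\ref{lem:simple}, using a disc on which the potential equals $E$.

After enlarging $R$, we can apply Lemma~\ref{lem:select}. We give the index $0$ to an eigenvalue that originates from $\la_0$. It lies in $\Lambda$ and satisfies $r/2\leq|k_0-k_*|\leq2r$.

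\emph{Step 2: the reflection coefficient.} Let $K$ be a closed disc containing $\{|\bx|\leq R\}$ and the support of $W$. All operators in this and the next step are compressed to $L^2(K)$. With $G:=(H(E+p)-\la)^{-1}$ and $c_k:=\ii/(2k\int\varphi^2\dd y)$, define
\begin{equation*}
d(k):={\det}_2(1+WG),\qquad \rho(k):=-c_k\int\Phi_k\,(1+WG)^{-1}W\Phi_k\,\dd\bx .
\end{equation*}
We have $(1+WG)^{-1}W=W-W(H(E+p+W)-\la)^{-1}W$, and the Riesz projection at $\la_j$ has the kernel $\psi_j(\bx)\psi_j(\bx')/\int\psi_j^2$. So $\rho$ has at most a simple pole at $k_j$, with residue a non-zero multiple of $I_j^2$. By \eqref{select}, $\rho$ satisfies Assumption~\ref{asm:rho}. Let $q_n(x)$ be given by Theorem~\ref{thm:line}. It vanishes on $K$ for large $n$. Put
\begin{equation*}
L_n:=H(E+p+q_n),\qquad Q_n:=E+p+q_n+W .
\end{equation*}

\emph{Step 3: the eigenvalues of $H(Q_n)$.} Let $\la\in\Lambda\cup\cD$ with $k\in\cA\cup\cE$. By Lemma~\ref{lem:guide}, $\la\in\sigma(L_n)$ exactly if $a_n(k)=0$. Since $a_n$ is a non-zero multiple of the Wronskian of the solutions decaying at $\pm\infty$, the multiplicity is the order of this zero. The formula for the one-dimensional Green function gives, on $K$,
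\begin{equation}\label{Green}
(L_n-\la)^{-1}=G+F_n+\frac{b_n}{a_n}c_k\,\Phi_k\otimes\Phi_k,
\end{equation}
where $\Phi_k\otimes\Phi_k$ has the kernel $\Phi_k(\bx)\Phi_k(\bx')$.

For $\la\in\Lambda$ with $k\in\cE$, the last two terms in \eqref{Green} tend to zero uniformly, by Lemma~\ref{lem:guide} and Theorem~\ref{thm:line}(i). As in the proof of Lemma~\ref{lem:stab}, the eigenvalues of $H(Q_n)$ in this region accumulate only at those of $H(E+p+W)$, and multiplicities are preserved at interior points.

For $k\in\cA$, define $d_n$ and $\rho_n$ as $d$ and $\rho$, with $G+F_n$ in place of $G$. By \eqref{Green},
\begin{equation*}
{\det}_2\big(1+W(L_n-\la)^{-1}\big)=d_n\Big(1-\rho_n\frac{b_n}{a_n}\Big)\exp\Big(-\frac{b_n}{a_n}c_k\int W\Phi_k^2\,\dd\bx\Big).
\end{equation*}
The Weinstein--Aronszajn formula, see \cite[Secs.~4, 5]{GLMZ}, states that the residue of the logarithmic derivative of the left side is the multiplicity for $H(Q_n)$ minus the multiplicity for $L_n$. The exponential contributes no residue. Hence the eigenvalues of $H(Q_n)$ with $k\in\cA$ are, with multiplicities, the zeros of $d_na_n-d_n\rho_nb_n$.

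Both ${\det}_2(1+S)$ and ${\det}_2(1+S)(1+S)^{-1}$ are holomorphic and locally Lipschitz functions of a Hilbert--Schmidt operator $S$, see \cite[Ch.~9]{Simon}. So Lemma~\ref{lem:guide} gives $|d_n-d|+|d_n\rho_n-d\rho|\ls e^{-5X_n}$. By Theorem~\ref{thm:line}(ii),
\begin{equation*}
d_na_n-d_n\rho_nb_n=d\,(a_n-\rho b_n)+\BigO(e^{-X_n})\to\frac{d(k)}{k-k_0}
\end{equation*}
uniformly on $\cA$. The zeros of $d$ are the $k_j$, and they are simple. By the Hurwitz theorem and \eqref{cover}, the eigenvalues of $H(Q_n)$ in $\Lambda$ converge to those of $H(E+p+W)$ \emph{with $\mu+k_0^2$ omitted}. We fix a large $n$.

\emph{Step 4: closing the waveguide.} For $\ell\in(0,\infty]$, let $t_\ell(x):=(1+\ii)\|p\|_\infty\one_{|x|>\ell}$ and
\begin{equation*}
Q^\ell:=E+p+t_\ell+q_n\one_{(-\ell,\ell)^2}+W,\qquad\text{so that}\quad Q^\infty=Q_n .
\end{equation*}
Since $\mu+\Sigma\subset\Sigma_0$, the inverse of $-\partial_x^2+t_\ell-k^2$ is bounded uniformly in $\ell$ and $\la\in\Lambda$. For a compact set $K'$, Lemma~\ref{lem:guide} gives
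\begin{equation*}
\|q_n\one_{\R^2\setminus K'}(H(E+p+t_\ell)-\la)^{-1}\|\leq\frac{\|q_n\one_{\R^2\setminus K'}\Pi\|}{\dist(\Lambda,\Sigma_0)}+\frac{CA}\Omega .
\end{equation*}
The second term is at most $1/4$ by the choice of $\Omega$. So is the first one if $K'$ is a large square, as $q_n$ and $\varphi$ decay. By the Neumann series, \eqref{reg} holds for $Q^\ell$ with $w=-W-q_n\one_{K'}$, uniformly in large $\ell\leq\infty$. Thus $Q_n$ is $\Lambda$-regular and $Q^\ell\to Q_n$ tamely. We fix a large finite $\ell$.

Outside a compact set, $Q^\ell$ takes values in $\Sigma_0$. Reversing the two replacements of Step 1, we change it far away to $E_1$, and still farther away to $\ii M$. The resulting potential $\widetilde Q$ satisfies (b). Each new value is either $E_1$ or lies within $\|p\|_\infty+A+1$ of $E+\Cq$. Since $E,E_1\in\la_0+\Cq$, the property (a) holds with $A_0:=\|p\|_\infty+A+1$, which depends only on $\vartheta$.
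\end{proof}

\section{Imaginary potentials}\label{sec:imag}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $V_*\geq0$ be continuous on $\R^2$ and let $R,\eps>0$. There exists an entire function $V$ on $\C^2$, positive on $\R^2$ and tending to $+\infty$ there, such that $|V-V_*|<\eps$ for $|\bx|\leq R$ and $\sigma(-\Delta+\ii V)=\emptyset$.
\end{theorem}

\subsection{Technical lemmas}

We first clear a horizontal strip of eigenvalues, at the cost of a non-negative real part of the potential.

\begin{lemma}\label{lem:strip}
Let $0\leq T<T'<M$. Let $V\geq0$ be bounded and equal to $M$ outside a compact set, and suppose that $H(\ii V)$ has no spectrum in $\{\Im\la\leq T\}$. For every $R$, there is a potential $Q$ such that $H(Q)$ has no spectrum in $\{\Im\la\leq T'\}$ and
\begin{enumerate}[(a)]
\item $Q=\ii V$ for $|\bx|\leq R$, and $Q=\ii M$ outside a compact set;
\item at every point, $Q=\ii V$ or $Q\in\ii T+\Cq$.
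\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many eigenvalues with $\Im\la\leq T'$. Each satisfies $\Re\la=\|\nabla\psi\|^2>0$, where $\psi$ is a normalized eigenfunction. So, for small $\eta,\vartheta>0$, they all lie in $\cR(T+\eta)$, where
\begin{equation*}
\cR(t):=\{\Im\la>t,\ \Re\la+\vartheta\Im\la>\vartheta T'+\eta\}.
\end{equation*}
Take $\delta$ and $A_0$ from Theorem~\ref{thm:push}, and put $\varkappa:=\eta/A_0$.

Suppose that a potential satisfies (a), (b), and that all its eigenvalues with $\Im\la\leq T'$ lie in $\cR(t)$, where $t\geq T+\eta$. Let
\begin{equation*}
\Lambda:=\{\Im\la\leq T'\}\setminus\cR(t+\varkappa\delta/2).
\end{equation*}
For $\la_0\in\Lambda\cap\cR(t)$, the sector $\la_0+\ii\varkappa\delta+\Sigma$ has a positive distance from $\Lambda$. Also $\Re\la_0>\eta$ and $\Im\la_0>T+\eta$, so $\la_0-\varkappa A_0(1+\ii)\in\ii T+\Cq$. Theorem~\ref{thm:push} therefore reduces the number of eigenvalues in $\Lambda$, preserves (a), (b), and keeps the remaining ones in the open set $\cR(t)$.

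After finitely many applications, $\Lambda$ contains no eigenvalue, so $t$ has increased by $\varkappa\delta/2$. This increment is fixed, and hence $t\geq T'$ is reached in finitely many rounds.
\end{proof}

Next, we remove the real part.

\begin{lemma}\label{lem:hom}
Let $U\geq0$ be smooth and equal to $M$ outside a compact set. Let $w$ be a compactly supported potential with values in $\Cq$ that vanishes for $|\bx|\leq R$. Suppose that $H(\ii U+w)$ has no spectrum in $\{\Im\la\leq T\}$, where $0\leq T<M$. Then the same is true for $H(\ii U+\ii S)$ with some $0\leq S\in C_0^\infty(\R^2)$ that vanishes for $|\bx|\leq R$.
\end{lemma}

\begin{proof}
We may assume that $w$ is constant, with positive real and imaginary parts, on each of finitely many disjoint dyadic squares in $|\bx|>R$, and zero elsewhere. Indeed, such functions approximate $w$ boundedly and a.e. The convergence is tame, since adding $\ii(M-U)$ gives \eqref{reg}, so Lemma~\ref{lem:stab} applies.

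Divide these squares into dyadic cells $C_j$ with side $\eps$ and centers $\bx_j$. On $C_j$, write $1/w=\ell_j-\ii/\kappa_j$ with $\ell_j,\kappa_j>0$. Fix a smooth radial $\chi\geq0$, supported in the unit disc, with $\int\chi=1$. Put
\begin{equation*}
a_j:=e^{-2\pi\ell_j/\eps^2},\qquad \chi_j:=a_j^{-2}\chi\big((\cdot-\bx_j)/a_j\big),\qquad S_\eps:=\eps^2\sum_j\kappa_j\chi_j .
\end{equation*}
Suppose that, along a sequence $\eps\to0$, the operator $H(\ii U+\ii S_\eps)$ has an eigenvalue $\la_\eps$ with $\Im\la_\eps\leq T$ and a normalized eigenfunction $u_\eps$. Then
\begin{equation}\label{energy}
\|\nabla u_\eps\|^2=\Re\la_\eps,\qquad \int(U+S_\eps)|u_\eps|^2=\Im\la_\eps\leq T .
\end{equation}

The functions $m_\eps:=S_\eps+|M-U|$ are bounded in $L^1$, and their integrals over discs of radius $t$ are $\ls(t+\eps)^2$. The eigenvalue equation and \eqref{energy} give
\begin{equation*}
1=\|u_\eps\|\ls\|(-\Delta+\ii M-\la_\eps)^{-1}m_\eps^{\frac12}\| .
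\end{equation*}
By Lemma~\ref{lem:high} with a small $t$, the $\la_\eps$ are bounded. Along a subsequence, $\la_\eps\to\la$, and $u_\eps\to u$ weakly in $H^1$ and strongly in $L^2_{\rm loc}$. By \eqref{energy}, the mass of $u_\eps$ outside a fixed compact set is at most $T/M<1$. Hence $u\neq0$.

It remains to identify the limit of $\ii S_\eps u_\eps$. Let $\Gamma_j$ solve $-\Delta\Gamma_j=\chi_j$ in $|\bx-\bx_j|<\eps/2$ with zero boundary values, and extend it by zero. Then $\|\Gamma_j\|\ls\eps$, and $\Gamma_j=\ell_j\eps^{-2}+\BigO(|\log\eps|)$ on the support of $\chi_j$. Put
\begin{equation*}
s_j:=\int\chi_ju_\eps,\qquad \tau_j^2:=\int\chi_j|u_\eps|^2,
\end{equation*}
and let $\bar u_j$ be the mean of $u_\eps$ over $C_j$. By \eqref{energy}, $\sum\eps^2\tau_j^2\ls1$.

The integral $\int\nabla\Gamma_j\cdot\nabla u_\eps$ equals $s_j$ minus the mean of $u_\eps$ over the circle $|\bx-\bx_j|=\eps/2$. By the trace and Poincar\'e inequalities, this mean is $\bar u_j+\BigO(\|\nabla u_\eps\|_{L^2(C_j)})$. Testing the eigenvalue equation with $\Gamma_j$, we get
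\begin{equation*}
|(1+\ii\kappa_j\ell_j)s_j-\bar u_j|\ls\|\nabla u_\eps\|_{L^2(C_j)}+\eps\|u_\eps\|_{L^2(C_j)}+\eps^2|\log\eps|\,\tau_j .
\end{equation*}
Thus $\sum\eps^2|(1+\ii\kappa_j\ell_j)s_j-\bar u_j|^2\to0$. Since $\ii\kappa_j/(1+\ii\kappa_j\ell_j)=w$ on $C_j$, for every $\phi\in C_0^\infty$ we obtain
\begin{equation*}
\ii\int S_\eps u_\eps\phi=\sum_j\ii\eps^2\kappa_js_j\phi(\bx_j)+o(1)\to\int wu\phi .
\end{equation*}
Therefore $H(\ii U+w)u=\la u$ with $\Im\la\leq T$, a contradiction.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:main} and \ref{thm:intro}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T_j:=j+\eps/4$. We construct entire functions $V_j$, real on $\R^2$ and tending there to constants $M_j>T_j$, such that $H(\ii V_j)$ has no spectrum in $\{\Im\la\leq T_j\}$.

To start, modify $V_*+\eps/2$ far outside the given disc to a continuous function that is at least $\eps/2$ and constant near infinity. Convolve it with a narrow Gaussian. This gives $V_0\geq\eps/2$ with $|V_0-V_*|\leq3\eps/4$ for $|\bx|\leq R$.

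Given $V_j$, we choose $R_j\geq R_{j-1}+1$ and $0<\eps_j\leq\eps_{j-1}/2$, where $R_{-1}:=R$ and $\eps_{-1}:=\eps/16$. We require that $V_j\geq T_j$ for $|\bx|\geq R_j/2$, and that the following holds.
\begin{itemize}
\item[$(*)$] Let $V\geq0$ be continuous, possibly unbounded, with $|V-V_j|\leq2\eps_j$ for $|\bx|\leq R_j$ and $V\geq T_j-2\eps_j$ for $|\bx|\geq R_j/2$. Then $H(\ii V)$ has no eigenvalue with $|\la|\leq T_j/2$.
\end{itemize}
To see that this is possible, let $u$ be a normalized eigenfunction for such an eigenvalue, so that $\|\nabla u\|^2\leq T_j$. Let $\chi$ be a rescaled cut-off, equal to $1$ for $|\bx|\leq R_j/2$ and supported in $|\bx|\leq R_j$. The resolvent of $H(\ii V_j)$ is bounded on $|\la|\leq T_j/2$, so
\begin{equation*}
\|\chi u\|\ls\|(H(\ii V_j)-\la)\chi u\|\ls\eps_j+R_j^{-1},
\end{equation*}
with constants depending only on $V_j$ and $T_j$. For large $R_j$ and small $\eps_j$, we get $\Im\la\geq(T_j-2\eps_j)(1-\|\chi u\|^2)>T_j/2$, a contradiction.

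We now construct $V_{j+1}$. By Lemmas~\ref{lem:back} and \ref{lem:stab}, we can replace $V_j$ by $M_{j+1}:=T_{j+1}+1$ outside a large disc of radius at least $R_j+1$, without creating spectrum in $\{\Im\la\leq T_j\}$. Lemma~\ref{lem:strip} then gives a potential $Q$ with no spectrum in $\{\Im\la\leq T_{j+1}\}$. It equals $\ii V_j$ for $|\bx|\leq R_j+1$ and takes values in $\ii T_j+\Cq$ for $|\bx|\geq R_j$.

Choose a smooth $U$ with $U=V_j$ for $|\bx|\leq R_j$, with $T_j\leq U\leq\Im Q$ elsewhere, and with $U=M_{j+1}$ near infinity. Let $S$ be given by Lemma~\ref{lem:hom} for $w=Q-\ii U$. The function $U+S-V_j$ is continuous, has a limit at infinity and vanishes for $|\bx|\leq R_j$. We set
\begin{equation*}
V_{j+1}:=V_j+e^{t\Delta}(U+S-V_j).
\end{equation*}
This function is entire and tends to $M_{j+1}$ on $\R^2$. As $t\to0$, it converges to $U+S$ uniformly on $\R^2$. By the formula for the heat kernel, it converges to $V_j$ uniformly on the ball of radius $R_j/3$ in $\C^2$. So, for small $t$, Lemma~\ref{lem:stab} shows that $H(\ii V_{j+1})$ has no spectrum in $\{\Im\la\leq T_{j+1}\}$. Moreover,
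\begin{equation*}
V_{j+1}\geq\min(V_j,T_j)-\eps_j\quad\text{on }\R^2,
\end{equation*}
and $|V_{j+1}-V_j|\leq\eps_j$ both on the real disc of radius $R_j$ and on the complex ball of radius $R_j/3$. In particular, all $V_j\geq\eps/8$.

The limit $V:=\lim V_j$ is entire. For every $j$, we have $|V-V_j|\leq2\eps_j$ for $|\bx|\leq R_j$, and $V\geq\min(V_j,T_j)-2\eps_j$ on $\R^2$. Thus $V$ is positive, tends to $+\infty$, and approximates $V_*$ as required. By $(*)$, the operator $H(\ii V)$ has no eigenvalue. As its resolvent is compact, its spectrum is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
For $d=2$, take $V$ from Theorem~\ref{thm:main}. The operator $A_2:=e^{-\ii\pi/4}H(\ii V)$ is m-sectorial and has empty spectrum. By the spectral mapping theorem for holomorphic semigroups, $\|e^{-tA_2}\|$ decays faster than any exponential as $t\to\infty$.

For $d\geq3$, use the potential $V(\bx)+|\bx'|^2$ on $\R^2\times\R^{d-2}$, and define $A_d$ accordingly. The semigroup $e^{-tA_d}$ is the tensor product of $e^{-tA_2}$ with a contraction semigroup. Hence $\int_0^\infty e^{\la t}e^{-tA_d}\dd t$ converges for every $\la\in\C$, and it is the inverse of $A_d-\la$.
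\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AIM}
\emph{List of open problems}, AIM workshop ``Mathematical aspects of physics with non-self-adjoint operators'', 2015, \texttt{aimath.org/pastworkshops/nonselfadjointproblems.pdf}.

\bibitem{Almog}
Y.~Almog, The stability of the normal state of superconductors in the presence of electric currents, \emph{SIAM J. Math. Anal.} 40 (2008), 824--850.

\bibitem{AH}
Y.~Almog and B.~Helffer, On the spectrum of non-selfadjoint Schr\"odinger operators with compact resolvent, \emph{Comm. Partial Differential Equations} 40 (2015), 1441--1466.

\bibitem{ABM}
V.~Arnaiz, J.-F.~Bony and L.~Michel, Semiclassical Schr\"odinger operators with purely imaginary potential, arXiv:2607.07301.

\bibitem{BB}
D.~Bilman and R.~Buckingham, Large-order asymptotics for multiple-pole solitons of the focusing nonlinear Schr\"odinger equation, arXiv:1807.09058.

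\bibitem{BBW}
D.~Bilman, R.~Buckingham and D.-S.~Wang, Far-field asymptotics for multiple-pole solitons in the large-order limit, arXiv:1911.04327.

\bibitem{Bogli}
S.~B\"ogli, Schr\"odinger operator with non-zero accumulation points of complex eigenvalues, \emph{Comm. Math. Phys.} 352 (2017), 629--639.

\bibitem{CM}
D.~Cioranescu and F.~Murat, A strange term coming from nowhere, in \emph{Topics in the Mathematical Modelling of Composite Materials}, Birkh\"auser, 1997, 45--93.

\bibitem{Davies}
E.~B.~Davies, Semi-classical states for non-self-adjoint Schr\"odinger operators, \emph{Comm. Math. Phys.} 200 (1999), 35--41.

\bibitem{DKKZ}
P.~Deift, S.~Kamvissis, T.~Kriecherbauer and X.~Zhou, The Toda rarefaction problem, \emph{Comm. Pure Appl. Math.} 49 (1996), 35--83.

\bibitem{FN}
H.~Flaschka and A.~C.~Newell, Monodromy- and spectrum-preserving deformations I, \emph{Comm. Math. Phys.} 76 (1980), 65--116.

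\bibitem{GLMZ}
F.~Gesztesy, Y.~Latushkin, M.~Mitrea and M.~Zinchenko, Non-self-adjoint operators, infinite determinants, and some applications, \emph{Russ. J. Math. Phys.} 12 (2005), 443--471; corrected version arXiv:math/0511371.

\bibitem{GS}
I.~C.~Gohberg and E.~I.~Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e, \emph{Math. USSR-Sb.} 13 (1971), 603--625.

\bibitem{Helffer}
B.~Helffer, \emph{Spectral Theory and its Applications}, Cambridge University Press, 2013.

\bibitem{JK}
D.~Jerison and C.~E.~Kenig, Unique continuation and absence of positive eigenvalues for Schr\"odinger operators, \emph{Ann. of Math.} 121 (1985), 463--494.

\bibitem{Miura}
R.~M.~Miura, Korteweg--de Vries equation and generalizations I, \emph{J. Math. Phys.} 9 (1968), 1202--1204.

\bibitem{RT}
J.~Rauch and M.~Taylor, Potential and scattering theory on wildly perturbed domains, \emph{J. Funct. Anal.} 18 (1975), 27--59.

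\bibitem{Simon}
B.~Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.

\bibitem{TE}
L.~N.~Trefethen and M.~Embree, \emph{Spectra and Pseudospectra}, Princeton University Press, 2005.

\bibitem{Wadati}
M.~Wadati, Construction of parity-time symmetric potential through the soliton theory, \emph{J. Phys. Soc. Japan} 77 (2008), 074005.

\bibitem{ZS}
V.~E.~Zakharov and A.~B.~Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, \emph{Soviet Phys. JETP} 34 (1972), 62--69.

\bibitem{Zhou}
X.~Zhou, The Riemann--Hilbert problem and inverse scattering, \emph{SIAM J. Math. Anal.} 20 (1989), 966--986.

\end{thebibliography}
}

\end{document}
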